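\documentclass[a4paper,10pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{rema}[theo]{Remark}
\newtheorem{lema}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\newtheorem{fak}[theo]{Fact}

\newcommand{\1}{\mathbf{1}}
\def\E{\mathbf{E}}
\def\P{\mathbf{P}}
\def\N{{\mathbb N}}
\def\Z{{\mathbb Z}}
\def\ccF{{\cal F}}
\def\ccH{{\cal H}}
\def\ccO{{\cal O}}
\def\ccS{{\cal S}}
\def\ls{\leqslant}
\def\gs{\geqslant}
\def\col{\mathrm{col}}

\begin{document}

\title{\bf The square-root bound for the chromatic number of a random subgraph is sharp}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G_p$ be obtained from a graph $G$ by keeping each edge independently with probability $p$. Bukh asked whether $\E\chi(G_{1/2})=\Omega(k/\log k)$ for all graphs of chromatic number $k$. The best known lower bound is $\sqrt k$. We prove that this bound is sharp up to a constant factor: for every $p<1$ and every large $k$ there is a $k$-chromatic graph $G$ such that $\chi(G_p)\ls 7\sqrt k$ with probability arbitrarily close to one. This also disproves, for every $p\in(1/2,1)$, the conjectured inequality $\E\chi(G_p)\gs c_p\chi(G)^p$. The construction rests on a guessing game for many players and on Dol'nikov's theorem.\\
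\textbf{\textit{Keywords:}} chromatic number, random subgraphs, hat guessing, Kneser graphs.\\
\textbf{\textit{AMS MSC 2020:}} 05C15, 05C80, 60C05.
\end{abstract}

\section{Introduction}
A classical theorem of Bollob\'as \cite{Bol} says that if we keep each edge of the complete graph $K_k$ independently with probability $1/2$, then the chromatic number of the resulting graph is asymptotically $k/(2\log_2k)$. Thus deleting a random half of the edges of a clique saves only a logarithmic factor in the number of colours. For a general graph $G$, write $G_p$ for the random subgraph in which each edge is kept independently with probability $p$. Bukh asked whether cliques are essentially the extreme case, that is, whether there is $c>0$ such that
\begin{equation}\label{eq:bukh}
\E\chi(G_{1/2})\gs c\,\frac{k}{\log k}\qquad\textrm{whenever }\chi(G)=k\gs 2,
\end{equation}
see \cite[Problem 1.1]{BKN} and \cite{Shi}.

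Several results point towards \eqref{eq:bukh}. The argument of Alon, Krivelevich and Sudakov \cite{AKS} gives it with $\log|V(G)|$ in place of $\log k$. Shinkar \cite{Shi} proved it for graphs with independence number $O(|V(G)|/k)$, and Mohar and Wu \cite{MW} proved its analogue for the fractional chromatic number. A spectral lower bound was found by Berkowitz, Devlin, Lee, Reichard and Townley \cite{BDLRT}. The lower tail of $\chi(G_{1/2})$ was estimated by Shinkar \cite{Shi} and by Bukh, Krivelevich and Narayanan \cite{BKN}.

In terms of $k$ alone, however, the best lower bound comes from a very short argument. The kept edges and the deleted edges form two graphs with the same distribution, and the product of their chromatic numbers is at least $k$. By the inequality between the means,
\begin{equation}\label{eq:sqrt}
\E\chi(G_{1/2})\gs\sqrt k .
\end{equation}
Shinkar asked whether one can at least do better when $p>1/2$, and his question was turned in \cite[Conjecture 1]{BDLRT} into the conjecture
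\begin{equation}\label{eq:power}
\E\chi(G_p)\gs c_p\,k^{p},\qquad c_p>0.
\end{equation}

We show that \eqref{eq:sqrt} already gives the correct order of magnitude, and that this remains so for every $p\in[1/2,1)$. In particular both \eqref{eq:bukh} and \eqref{eq:power} fail.

The proof has two parts. In the probabilistic part we construct a graph whose edges have $\ell$ directions. Each of $\ell$ players sees a typical random subgraph and must choose a set of vertices spanning no surviving edge of that player's direction. The players cannot communicate, and their subgraphs may be coupled arbitrarily. Nevertheless the chosen sets always have a large grid in common. The mechanism extends one known from hat guessing on complete bipartite graphs, due to Butler, Hajiaghayi, Kleinberg and Leighton \cite{BHKL} (see also Alon, Ben-Eliezer, Shangguan and Tamo \cite{ABST}): if all guesses of one side fail, then the other side obtains a short list of possibilities for what it cannot see.

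In the colouring part we assemble a sequence of such graphs into one graph of large chromatic number. Its vertices define functions, and two vertices are joined when these functions differ everywhere, as in the long code constructions of Dinur, Mossel and Regev \cite{DMR}. The idea of using a theorem of Kneser type to extract a bounded number of special coordinates from a colouring is due to Dinur, Regev and Smyth \cite{DRS}.

\medskip
\noindent\textbf{Organization of the paper.} Section \ref{sec:main} contains the statements of the main result, Theorem \ref{thm:main}, and of the result on common grids, Theorem \ref{thm:grid}. In Section \ref{sec:app} we derive the former from the latter. In Section \ref{sec:grid} we reduce Theorem \ref{thm:grid} to a game on a weighted hypergraph, and in Section \ref{sec:game} we show how to win this game. A glossary of the main objects precedes the references.

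\medskip
\noindent\textbf{Notation.} We write $\N=\{1,2,\ldots\}$, $[n]=\{1,\ldots,n\}$, and $\Z_d$ for the cyclic group of order $d\gs2$. Expectations and densities on $\Z_d^m$ refer to the uniform measure. For a weight function $\lambda$ we put $\lambda(F)=\sum_{x\in F}\lambda(x)$. A family of sets is \emph{intersecting} if any two of its members, equal or not, have a common element.

\section{Main results}\label{sec:main}
Our main result is the following.
\begin{theo}\label{thm:main}
There is a numerical constant $k_0$ such that for every integer $k\gs k_0$ and all $p,\eta\in(0,1)$ there exists a finite graph $G$ with
\[\chi(G)=k\qquad\textrm{and}\qquad \P\big(\chi(G_p)\ls 7\sqrt k\big)\gs1-\eta .\]
\end{theo}
\begin{coro}\label{cor:main}
For every $k\gs k_0$ and every $p\in[1/2,1)$,
\[\sqrt k\ls\inf\{\E\chi(G_p):\ G\textrm{ finite},\ \chi(G)=k\}\ls7\sqrt k .\]
\end{coro}
\begin{proof}
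The lower bound follows from \eqref{eq:sqrt} and monotonicity in $p$. The graph in Theorem \ref{thm:main} satisfies $\E\chi(G_p)\ls7\sqrt k+\eta k$, and $\eta$ is arbitrary.
\end{proof}
\begin{rema}
For every fixed $p\in(0,1/2]$, Theorem \ref{thm:main} also refutes \cite[Conjecture 2]{BDLRT}, which asserts that $K_k$ minimizes $\E\chi(G_p)$ among $k$-chromatic graphs. We do not prove a matching lower bound for $p<1/2$, and we do not claim that the constant $7$ is optimal.
\end{rema}

\noindent To state the probabilistic ingredient we need some terminology.
\begin{defi}
An $(\ell,d)$-typed graph is a finite graph $\Gamma$ together with a map $\tau=(\tau_1,\ldots,\tau_\ell):V(\Gamma)\to\Z_d^\ell$, called the type, such that the types of the two ends of any edge differ in exactly one coordinate. This coordinate is the direction of the edge. A grid is a set $W\subset V(\Gamma)$ which has exactly one vertex of each type, and in which any two vertices whose types differ in exactly one coordinate are adjacent.
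\end{defi}
\begin{theo}\label{thm:grid}
Let $\ell\gs0$, $d\gs2$ and $p,\eta\in(0,1)$. There exist an $(\ell,d)$-typed graph $\Gamma$, a family $\Sigma$ of subsets of $E(\Gamma)$ with $\P(E(\Gamma_p)\in\Sigma)\gs1-\eta$, and maps $U_1,\ldots,U_\ell:\Sigma\to2^{V(\Gamma)}$ such that
\begin{itemize}
\item[(i)] for $\omega\in\Sigma$ and $i\in[\ell]$, no edge of $\omega$ of direction $i$ has both ends in $U_i(\omega)$;
\item[(ii)] for all $\omega_1,\ldots,\omega_\ell\in\Sigma$, the set $U_1(\omega_1)\cap\ldots\cap U_\ell(\omega_\ell)$ contains a grid.
\end{itemize}
\end{theo}
\noindent It is essential that (ii) holds for all $\ell$-tuples in $\Sigma$, and not just for most of them. In the application the tuple is dictated by a colouring over which we have no control.

\section{Application to colourings and proof of Theorem \ref{thm:main}}\label{sec:app}
In this section we assume Theorem \ref{thm:grid}. We need two auxiliary facts. The first is Dol'nikov's extension of the Lov\'asz--Kneser theorem \cite{Dol}, see also \cite[Theorem 3.4.1]{Mat}.
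\begin{fak}\label{fact:dol}
Let $\ccF$ be a union of $r$ intersecting families of subsets of a finite set $\Omega$. Then there is a partition $\Omega=Z\cup P_+\cup P_-$, with empty parts allowed, such that $|Z|\ls r$ and neither $P_+$ nor $P_-$ contains a member of $\ccF$.
\end{fak}

\noindent We call $x,x'\in\Z_d^m$ \emph{apart} if they differ in every coordinate. The next lemma uses Fourier analysis on powers of complete graphs, as in \cite{ADFS}, and an entropy estimate for the first Fourier level, in the manner of \cite{IMR}.
\begin{lema}\label{lem:apart}
Let $m\gs1$ and $d\gs2$.
\begin{itemize}
\item[(a)] If $A,A'\subset\Z_d^m$ have densities greater than $1/d$, then some $x\in A$ and $x'\in A'$ are apart.
\item[(b)] Suppose that $k>ed$ and
\begin{equation}\label{eq:kd}
\frac{k}{d(d-1)}\cdot\frac{\ln k}{\ln(k/d)-1}+\frac{k}{(d-1)^2}<1 .
\end{equation}
Let each of the functions $g,g':\Z_d^m\to[0,1]$ have mean at least $1/k$ and integral at most $d^{-2}$ over every set of the form $\{x:x_j=a\}$. Then $g(x)g'(x')>0$ for some $x,x'$ which are apart.
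\end{itemize}
\end{lema}
\begin{proof}
Let $(x,x')$ be uniformly distributed on the pairs which are apart. A nontrivial character of $\Z_d$ has mean $-1/(d-1)$ on $\Z_d\setminus\{0\}$. Hence for real functions $\nu,\nu'$ of mean $1$,
\begin{equation}\label{eq:fourier}
\E\,\nu(x)\nu'(x')=1+\sum_{\zeta\neq0}\Big(\frac{-1}{d-1}\Big)^{|\zeta|}\,\widehat\nu(\zeta)\,\overline{\widehat{\nu'}(\zeta)},
\end{equation}
where $|\zeta|$ is the number of nonzero coordinates of $\zeta\in\Z_d^m$. In both parts we show that this expectation is positive.

In (a) let $\nu,\nu'$ be the indicators of $A,A'$, normalized to have mean $1$. Their variances are less than $d-1$. By the Cauchy--Schwarz inequality the sum in \eqref{eq:fourier} has modulus less than $1$.

In (b) let $\nu=g/\E g$ and $\nu'=g'/\E g'$. Then $\nu\ls k$, so $\E\nu^2\ls k$ and $\E\nu\ln\nu\ls\ln k$. The marginals $\nu_j(a)=\E(\nu\mid x_j=a)$ are bounded by $q:=k/d$. The function
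\[t\mapsto\frac{t\ln t-t+1}{(t-1)^2}=\int_0^1\frac{1-s}{1+s(t-1)}\,ds\]
is decreasing, and at $t=q$ it is at least $(\ln q-1)/q$. Together with the subadditivity of Shannon entropy this gives
\[\sum_{|\zeta|=1}|\widehat\nu(\zeta)|^2=\sum_{j=1}^m\E(\nu_j-1)^2\ls\frac{q}{\ln q-1}\sum_{j=1}^m\E\nu_j\ln\nu_j\ls\frac{q\,\E\nu\ln\nu}{\ln q-1}\ls\frac{q\ln k}{\ln q-1}.\]
The same estimates hold for $\nu'$. We apply the Cauchy--Schwarz inequality separately to the terms with $|\zeta|=1$ and to those with $|\zeta|\gs2$. It follows that the modulus of the sum in \eqref{eq:fourier} is at most the left-hand side of \eqref{eq:kd}.
\end{proof}

\noindent Fix $k,p,\eta$ as in Theorem \ref{thm:main} and put
\[d:=\Big\lfloor\frac74\sqrt k\Big\rfloor,\qquad \ell:=2k,\qquad I:=\{+,-,0\}\cup[\ell].\]
As $k\to\infty$, the left-hand side of \eqref{eq:kd} tends to $3\cdot16/49<1$. We choose $k_0$ so that $k>ed$ and \eqref{eq:kd} hold for $k\gs k_0$.

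We now construct a countable graph $G^\infty$. First we define recursively typed graphs $\Gamma^n$ and finite nonempty sets $\Sigma_n$, $n\in\N$. Suppose that $\Phi_{n-1}:=\Sigma_1\times\ldots\times\Sigma_{n-1}$ is known ($\Phi_0$ is a single point). A \emph{pattern of level $n$} is a map $\rho:\Phi_{n-1}\to I$ which takes each value from $[\ell]$ at most once. Let $N_n$ be the number of pairs $(\rho,u)$, where $\rho$ is a pattern of level $n$ and $u\in\Z_d^I$. We obtain $\Gamma^n$, $\Sigma_n$ and $U^n_1,\ldots,U^n_\ell$ from Theorem \ref{thm:grid}, applied with
\[p_n:=1-(1-p)^{N_n}\quad\textrm{and}\quad\eta_n:=2^{-n}\eta\]
in place of $p$ and $\eta$. Let $\Phi:=\prod_{n}\Sigma_n$, which is compact in the product topology. For $\varphi\in\Phi$ we write $\varphi(n)$ for its $n$-th coordinate and $\varphi|_n\in\Phi_n$ for its first $n$ coordinates.

The vertices of $G^\infty$ are all quadruples $w=(n,\rho,u,v)$, where $\rho$ is a pattern of level $n$, $u\in\Z_d^I$ and $v\in V(\Gamma^n)$. With such a vertex we associate the vector $y(w)\in\Z_d^I$ given by
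\[y_\iota(w):=u_\iota+\sum_{j\in[\ell]}\tau_j(v)\ \ \textrm{for }\iota\in\{+,-,0\},\qquad y_i(w):=u_i+\sum_{j\in[\ell]\setminus\{i\}}\tau_j(v)\ \ \textrm{for }i\in[\ell].\]
For fixed $n,\rho,v$, the map $u\mapsto y(w)$ is a translation of $\Z_d^I$. Every $\varphi\in\Phi$ defines a map $c_\varphi$ from the vertices to the set $\{+,-,0,\ast\}\times\Z_d$ of $4d$ colours. Namely, with $\iota=\rho(\varphi|_{n-1})$,
\begin{equation}\label{eq:colour}
c_\varphi(w):=\begin{cases}
(\iota,y_\iota(w))&\textrm{if }\iota\in\{+,-\},\\
(\ast,y_\iota(w))&\textrm{if }\iota\in[\ell]\textrm{ and }v\in U^n_\iota(\varphi(n)),\\
(0,y_0(w))&\textrm{otherwise.}
\end{cases}
\end{equation}
The edge set of $G^\infty$ is the union of the following two sets.
\begin{itemize}
\item \emph{Safe edges} join $w$ and $w'$ whenever $c_\varphi(w)\neq c_\varphi(w')$ for all $\varphi\in\Phi$.
\item \emph{Fragile edges} join $(n,\rho,u,v)$ and $(n,\rho,u,v')$ whenever $vv'\in E(\Gamma^n)$. We call such an edge a copy of $vv'$.
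\end{itemize}

\begin{lema}\label{lem:upper}
With probability at least $1-\eta$ the graph $G^\infty_p$ is $4d$-colourable.
\end{lema}
\begin{proof}
Let $\omega_n$ be the set of those edges of $\Gamma^n$ for which at least one of the $N_n$ copies is kept. It contains each edge independently with probability $p_n$. So with probability at least $1-\eta$ the sequence $\varphi=(\omega_n)_{n\in\N}$ belongs to $\Phi$. We check that $c_\varphi$ is then a proper colouring of $G_p^\infty$.

Safe edges are never monochromatic. Suppose that a copy of $vv'\in E(\Gamma^n)$ is monochromatic, and let $i$ be the direction of $vv'$. The vectors $y$ of its two ends differ in all coordinates except the $i$-th. Both ends have the same pattern, so both must fall under the second case of \eqref{eq:colour} with $\iota=i$. Thus $v,v'\in U_i^n(\omega_n)$. By Theorem \ref{thm:grid}(i) we have $vv'\notin\omega_n$, so this copy has been deleted.
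\end{proof}

\noindent It remains to show that $G^\infty$ is not $k$-colourable. Assume to the contrary that $\col:V(G^\infty)\to[k]$ is a proper colouring. We first find, at each level, patterns on which no colour class is concentrated on a single value of $y_+$ or $y_-$.

\begin{lema}\label{lem:kneser}
For every $n$ there is a partition $\Phi_{n-1}=Z^n\cup P^n_+\cup P^n_-$ with $|Z^n|\ls\ell$ and the following property. If $\iota\in\{+,-\}$ and $\rho$ is a pattern of level $n$ with $\rho^{-1}(\iota)\subset P^n_\iota$, then for all $v\in V(\Gamma^n)$, $c\in[k]$ and $a\in\Z_d$,
\begin{equation}\label{eq:flat}
\P\big(\col(w)=c,\ y_\iota(w)=a\big)\ls d^{-2},
\end{equation}
where $w=(n,\rho,u,v)$ and $u$ is uniform on $\Z_d^I$.
\end{lema}
\begin{proof}
For $c\in[k]$ and $\iota\in\{+,-\}$, let $\ccF_{c,\iota}$ consist of the sets $\rho^{-1}(\iota)$, where $\rho$ runs over the patterns of level $n$ for which \eqref{eq:flat} fails for some $v$ and $a$. There are $2k=\ell$ such families. By Fact \ref{fact:dol} it suffices to show that each of them is intersecting.

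By symmetry let $\iota=+$. Suppose that \eqref{eq:flat} fails for $(\rho,v,a)$ and for $(\rho',v',a')$, with the same $c$, and that $\rho^{-1}(+)\cap\rho'^{-1}(+)=\emptyset$. Patterns take each value from $[\ell]$ at most once. Hence there is a permutation $\pi$ of $[\ell]$ such that $\pi(i)=i'$ whenever $i,i'\in[\ell]$ and $\rho^{-1}(i)\cap\rho'^{-1}(i')\neq\emptyset$.

Consider the vectors $(y_\iota(w))_{\iota\neq+}$ of those vertices $w=(n,\rho,u,v)$ which satisfy $\col(w)=c$ and $y_+(w)=a$. They form a set of density greater than $1/d$ in $\Z_d^{\ell+2}$. The same holds for $(\rho',v',a')$. After permuting coordinates by $\pi$, Lemma \ref{lem:apart}(a) gives vertices $w=(n,\rho,u,v)$ and $w'=(n,\rho',u',v')$ of colour $c$ such that
\[y_-(w)\neq y_-(w'),\qquad y_0(w)\neq y_0(w'),\qquad y_i(w)\neq y_{\pi(i)}(w')\ \textrm{ for }i\in[\ell].\]
These inequalities rule out a common value of $c_\varphi(w)$ and $c_\varphi(w')$ with first entry $-$, $0$ or $\ast$. The first entry $+$ is ruled out by $\rho^{-1}(+)\cap\rho'^{-1}(+)=\emptyset$. So $ww'$ is a safe edge with both ends of colour $c$, a contradiction.
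\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We continue with the colouring $\col$. For each $n$ choose $z_1^n,\ldots,z_\ell^n\in\Phi$ such that $Z^n\subset\{z^n_i|_{n-1}:i\in[\ell]\}$. By compactness, along some subsequence $z_i^n\to z_i\in\Phi$ for every $i\in[\ell]$. Choose $J\subset[\ell]$ so that $(z_i)_{i\in J}$ lists the points $z_1,\ldots,z_\ell$ without repetitions. From the subsequence we can select a set $\mathcal N$ of $k+1$ levels such that the points $z_i|_{n-1}$, $i\in J$, are distinct for each $n\in\mathcal N$, and
\begin{equation}\label{eq:conv}
z_i^{n'}|_n=z_i|_n\qquad\textrm{for all }i\in[\ell]\textrm{ and all }n<n'\textrm{ in }\mathcal N.
\end{equation}
For $n\in\mathcal N$ define a pattern $\rho_n$ as follows. It takes the value $i$ at $z_i|_{n-1}$ for $i\in J$. On the remaining points of $Z^n$, $P_+^n$ and $P_-^n$ it takes the values $0$, $+$ and $-$ respectively. By Theorem \ref{thm:grid}(ii) there is a grid
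\[W_n\subset U_1^n(z_1(n))\cap\ldots\cap U^n_\ell(z_\ell(n)).\]
Put $T_n:=\{(n,\rho_n,u,v):u\in\Z_d^I,\ v\in W_n\}$, and let $\bar y(w)\in\Z_d^{\ell+2}$ be the vector $y(w)$ with the coordinate $0$ removed.

\emph{Step 1. If $n<n'$ belong to $\mathcal N$, $w\in T_n$, $w'\in T_{n'}$, and $\bar y(w),\bar y(w')$ are apart, then $ww'$ is a safe edge.}

Fix $\varphi\in\Phi$ and let $\iota=\rho_{n'}(\varphi|_{n'-1})$. If $\iota\in\{+,-\}$, then $c_\varphi(w')=(\iota,y_\iota(w'))$. This differs from $c_\varphi(w)$ because $y_\iota(w)\neq y_\iota(w')$. Otherwise $\iota\in J\cup\{0\}$, and $\varphi|_n=z_i|_n$ for some $i\in J$. Indeed, if $\iota\in J$ we take $i=\iota$, and if $\iota=0$ we use \eqref{eq:conv}. By the choice of $\rho_n$ and $W_n$ we get $c_\varphi(w)=(\ast,y_i(w))$. On the other hand $c_\varphi(w')$ is either $(0,y_0(w'))$ or $(\ast,y_i(w'))$. In both cases the two colours differ.

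\emph{Step 2. If $w$ is uniform on $T_n$, then $\P(\col(w)=c,\ y_\iota(w)=a)\ls d^{-2}$ for all $c\in[k]$, $a\in\Z_d$ and $\iota\in I\setminus\{0\}$.}

For $\iota\in\{+,-\}$ we average \eqref{eq:flat} over $v\in W_n$. Let $\iota=i\in[\ell]$. The grid $W_n$ splits into cliques of size $d$ whose edges have direction $i$. Hence $T_n$ splits into cliques of size $d$ formed by fragile edges, and $y_i$ is constant on each of them. Each clique has at most one vertex of colour $c$. So the probability in question is at most $\P(y_i(w)=a)/d=d^{-2}$.

\emph{Step 3. Conclusion.}

On each $T_n$ some colour is taken by at least a $1/k$ fraction of the vertices. Since $|\mathcal N|=k+1$, one colour $c$ does so on two sets $T_n$ and $T_{n'}$ with $n<n'$. For $w$ uniform on $T_n$, the vector $\bar y(w)$ is uniform on $\Z_d^{\ell+2}$. Put $g(x):=\P(\col(w)=c\mid\bar y(w)=x)$, and define $g'$ from $T_{n'}$ in the same way. By Step 2 these functions satisfy the assumptions of Lemma \ref{lem:apart}(b). We obtain $w\in T_n$ and $w'\in T_{n'}$, both of colour $c$, such that $\bar y(w)$ and $\bar y(w')$ are apart. By Step 1 they are adjacent, a contradiction.

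Thus $G^\infty$ is not $k$-colourable. By the de Bruijn--Erd\H os theorem \cite{dBE}, it has a finite subgraph which is not $k$-colourable. Deleting vertices one at a time we reach a finite subgraph $G$ with $\chi(G)=k$. Lemma \ref{lem:upper} gives $\chi(G_p)\ls4d\ls7\sqrt k$ with probability at least $1-\eta$.
\end{proof}

\section{Proof of Theorem \ref{thm:grid}}\label{sec:grid}
We build a grid for $\ell$ players from $d$ grids for $\ell-1$ players, which lie in $d$ separate pieces. The remaining player has to choose pieces between which all edges of the last direction are deleted. The difficulty is that each of the other players fails on a few pieces, and only that player knows which. The following game isolates this problem.

Fix $d\gs2$. A \emph{board} is a triple $(X,\lambda,\ccH)$, where $X$ is a finite nonempty set, $\lambda:X\to\N$, and $\ccH$ is a family of $d$-element subsets of $X$, any two of which share at most one point. A set $F\subset X$ is \emph{light} if $\lambda(F)\ls|X|$. A family $A\subset\ccH$ is \emph{separated} if no member of $\ccH$ meets two different members of $A$. The members of a separated family are pairwise disjoint, and
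\begin{equation}\label{eq:sep}
e\in\ccH,\quad \Big|e\cap\bigcup A\Big|\gs2\quad\Longrightarrow\quad e\in A .
\end{equation}
For a function $\sigma:\N\to(0,1]$, let $O_\sigma$ be the random subfamily of $\ccH$ which contains each $e$ independently with probability $\sigma(\max_{x\in e}\lambda(x))$.

\begin{defi}
A strategy for $\ell$ players consists of a collection $\ccO$ of subfamilies of $\ccH$ and of maps $A_1,\ldots,A_\ell$. Each $A_i$ assigns to every $O\in\ccO$ and every light set $F$ a separated family $A_i(O,F)\subset O$. The strategy is winning if, for all $O_1,\ldots,O_\ell\in\ccO$ and all light sets $F_1,\ldots,F_\ell$, some member of $\bigcup_iA_i(O_i,F_i)$ is disjoint from $F_1\cup\ldots\cup F_\ell$.
\end{defi}
\noindent We think of $O_i$ as the sets available to player $i$, and of $F_i$ as the faults which only this player sees.

\begin{theo}\label{thm:game}
For every $\ell\gs1$, every $\sigma:\N\to(0,1]$ and every $C>0$ there exist a board $(X,\lambda,\ccH)$ and a winning strategy for $\ell$ players on it such that $\P(O_\sigma\notin\ccO)\ls e^{-C|X|}$.
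\end{theo}
\noindent We may assume that $\ccO$ is closed under taking larger subfamilies of $\ccH$, since a player can ignore some of the available sets. The probability bound then remains valid when the inclusion probabilities are increased.

\begin{proof}[Proof of Theorem \ref{thm:grid}]
We use induction on $\ell$. For $\ell=0$ a single vertex will do, the empty intersection in (ii) being $V(\Gamma)$. Let $\ell\gs1$ and $b:=4/\eta$. For $t\in\N$, let $\Gamma^{(t)}$ be the $(\ell-1,d)$-typed graph given by the induction hypothesis with $b^{-t}/(\ell d)$ in place of $\eta$. Put
\[n_t:=\max_{s\ls t}|V(\Gamma^{(s)})|,\qquad\sigma(t):=(1-p)^{\ell d^2n_t^2}.\]
Take a board and a strategy from Theorem \ref{thm:game} for $\ell$, $\sigma$ and $C=\ln(2/\eta)$.

For every $x\in X$, $i\in[\ell]$ and $a\in\Z_d$, let $\Gamma_{x,i,a}$ be a separate copy of $\Gamma^{(\lambda(x))}$, which we call a \emph{piece}. We index the coordinates of its types by $[\ell]\setminus\{i\}$ and add an $i$-th coordinate equal to $a$. Thus the piece comes with its own family $\Sigma$ and with maps $U_j$ for $j\neq i$.

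Fix an enumeration $e=\{e_a:a\in\Z_d\}$ of every $e\in\ccH$. For all $i$ and all $a\neq a'$, join a vertex of $\Gamma_{e_a,i,a}$ to a vertex of $\Gamma_{e_{a'},i,a'}$ whenever their types differ only in the $i$-th coordinate. We say that these new edges \emph{belong to} $e$. Two points of $X$ lie in at most one member of $\ccH$, so each new edge belongs to exactly one $e$. At most $\ell d^2n_t^2$ edges belong to $e$, where $t=\max_{x\in e}\lambda(x)$. The pieces and the new edges form $\Gamma$.

For $\omega\subset E(\Gamma)$, let $O(\omega)$ be the family of those $e\in\ccH$ to which no edge of $\omega$ belongs. Let $F(\omega)$ be the set of those $x$ for which the restriction of $\omega$ to some piece $\Gamma_{x,i,a}$ lies outside the family $\Sigma$ of that piece. Define
\[\Sigma:=\{\omega:\ O(\omega)\in\ccO\textrm{ and }F(\omega)\textrm{ is light}\}.\]
Let $\omega=E(\Gamma_p)$. The events $e\in O(\omega)$ are independent and have probabilities at least $\sigma(\max_{x\in e}\lambda(x))$. Hence $\P(O(\omega)\notin\ccO)\ls\eta/2$. The events $x\in F(\omega)$ are independent and have probabilities at most $b^{-\lambda(x)}$. Hence $\E\, b^{\lambda(F(\omega))}\ls2^{|X|}$, and by Markov's inequality $F(\omega)$ fails to be light with probability at most $(2/b)^{|X|}\ls\eta/2$. So $\P(\omega\in\Sigma)\gs1-\eta$.

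For $\omega\in\Sigma$ and $i\in[\ell]$, write $A_i(\omega)=A_i(O(\omega),F(\omega))$. Let $U_i(\omega)$ be the union of
\begin{itemize}
\item the whole pieces $\Gamma_{e_a,i,a}$ with $e\in A_i(\omega)$ and $a\in\Z_d$;
\item the sets $U_i$ determined by the restriction of $\omega$ in all pieces $\Gamma_{x,j,a}$ with $x\notin F(\omega)$, $j\neq i$ and $a\in\Z_d$.
\end{itemize}
To verify (i), consider an edge of direction $i$ with both ends in $U_i(\omega)$. If it lies inside a piece $\Gamma_{x,j,a}$, then $j\neq i$, and the edge is not in $\omega$ by the induction hypothesis. Otherwise it belongs to some $e\in\ccH$, and two points of $e$ lie in $\bigcup A_i(\omega)$. By \eqref{eq:sep} we have $e\in A_i(\omega)\subset O(\omega)$, so again the edge is not in $\omega$.

To verify (ii), let $\omega_1,\ldots,\omega_\ell\in\Sigma$. As the strategy is winning, there are $i$ and $e\in A_i(\omega_i)$ such that $e$ is disjoint from all the sets $F(\omega_j)$. By the induction hypothesis, each piece $\Gamma_{e_a,i,a}$ contains a grid in the directions $[\ell]\setminus\{i\}$ which lies in $\bigcap_{j\neq i}U_j(\omega_j)$. These $d$ grids also lie in $U_i(\omega_i)$. The edges belonging to $e$ make their union a grid of $\Gamma$.
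\end{proof}

\section{Proof of Theorem \ref{thm:game}}\label{sec:game}
The proof is by induction on $\ell$. The board will have two parts, $Y$ and $Z$. The part $Y$ is covered by many overlapping boards for $\ell-1$ players. Each of the first $\ell-1$ players plays on a sparse selection of these boards, and the selection encodes that player's faults in $Z$. We show that either the game is won on $Y$, or some player can compute a short list which contains the fault set in $Z$ of another player. In the second case the former acts for both, and the game is won on $Z$ by $\ell-1$ players.

We use the bounded differences inequality \cite{McD}: if a function $H$ of at most $M$ independent variables changes by at most $c$ when one variable is changed, then
\begin{equation}\label{eq:mcd}
\P(H-\E H\gs sM)\ls\exp(-2s^2M/c^2)\qquad\textrm{for }s>0.
\end{equation}
For $\ell\gs2$ put
\[b:=400\ell,\qquad f(t):=2(2b)^t .\]
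The first lemma constructs $Y$.

\begin{lema}\label{lem:blocks}
Let $X'$ be a set of $n\gs1$ points with weights $\lambda':X'\to\N$, and let $t_*=\max\lambda'$. Put $\delta:=2^{-n}/(100\ell)$ and let $\Delta\gs\delta^{-2}$ be an integer. There is $K\gs1$ such that the following holds for every sufficiently large $N$ divisible by $2^{t_*}$, with $M:=\Delta N$.

There exist a set $Y$ with $|Y|\ls N$, weights $\lambda:Y\to\N$, maps $\psi_1,\ldots,\psi_M:X'\to Y$ with $\lambda\circ\psi_m=f\circ\lambda'$, and a set $B\subset[M]$ with $|B|\gs(1-2\delta)M$, which have the properties below. Here $Y_m:=\psi_m(X')$, and two different indices $m,m'$ are called close if some $Y_{m''}$, $m''\in[M]$, meets both $Y_m$ and $Y_{m'}$.
\begin{itemize}
\item[(a)] The maps $\psi_m$, $m\in B$, are injective, and $|Y_m\cap Y_{m'}|\ls1$ for different $m,m'\in B$.
\item[(b)] Every $m\in B$ is close to at most $K$ indices.
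\item[(c)] If $F\subset Y$ and $\lambda(F)\ls2N$, then $Y_m\cap F=\emptyset$ for at least $(100\ell-1)\delta M$ indices $m\in[M]$, and $\lambda'(\psi_m^{-1}(F))>n$ for at most $2\delta M$ indices $m\in[M]$.
\end{itemize}
\end{lema}
\begin{proof}
Let $Y$ be the disjoint union of sets $Y^{(t)}$, $t\in\lambda'(X')$, where $Y^{(t)}$ consists of $2^{-t}N$ points of weight $f(t)$. Choose all the values $\psi_m(x)\in Y^{(\lambda'(x))}$ uniformly and independently.

If $\lambda(F)\ls2N$, then the density of $F$ in $Y^{(t)}$ is at most $2^{t+1}/f(t)=b^{-t}$. Therefore
\[\P(Y_m\cap F=\emptyset)\gs2^{-n}=100\ell\delta,\qquad \E\,b^{\lambda'(\psi_m^{-1}(F))}\ls2^n .\]
The second bound gives $\P(\lambda'(\psi_m^{-1}(F))>n)\ls(200\ell)^{-n}\ls\delta$. By \eqref{eq:mcd} and the union bound over $F$, property (c) fails with probability at most $2^{N+1}e^{-2\delta^2M}\ls2^{N+1}e^{-2N}$, which tends to $0$.

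Let $h:=n^22^{t_*}$ and $K_0:=h\Delta+h^2\Delta^2$. The map $\psi_m$ is not injective with probability at most $h/N$. Given $\psi_m$, another set $Y_{m'}$ meets $Y_m$ with probability at most $h/N$, and it shares two points with $Y_m$ with probability at most $(h/N)^2$. Call $m$ defective if $\psi_m$ is not injective or $|Y_m\cap Y_{m'}|\gs2$ for some $m'\neq m$. The expected number of defective indices is at most $K_0$. The expected number of ordered close pairs is at most $M^2h/N+M^3(h/N)^2=K_0M$.

By Markov's inequality, for large $N$ there is an outcome which satisfies (c) and has at most $3K_0\ls\delta M$ defective indices and at most $3K_0M$ ordered close pairs. Put $K:=3K_0/\delta$. At most $\delta M$ indices are close to more than $K$ others. We obtain $B$ by removing these and the defective indices from $[M]$.
\end{proof}

\noindent The second lemma provides the selections and the short lists.

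\begin{lema}\label{lem:lists}
Let $\ell\gs2$, $K\gs1$ and $\delta\in(0,1)$. Put $\gamma:=\delta/K$ and $\xi:=\delta\gamma^{\ell-1}$. There are $L,M_0\in\N$ and $\kappa>0$ with the following property. Given $M\gs M_0$, a graph on $[M]$ of maximum degree at most $K$, and a set $\ccS$ with $|\ccS|\ls e^{\kappa M}$, one can find sets $S_\alpha\subset[M]$, $\alpha\in\ccS$, such that
\begin{itemize}
\item[(a)] for every $\alpha$, the set $S^*_\alpha$ of those elements of $S_\alpha$ which have a neighbour in $S_\alpha$ satisfies $|S^*_\alpha|\ls\delta\gamma M+\xi M$;
\item[(b)] for every $Q\subset[M]$ there is a list $\Lambda(Q)\subset\ccS$ with $|\Lambda(Q)|\ls L$ such that, for all $0\ls r<\ell$ and all distinct $\alpha_1,\ldots,\alpha_r\in\ccS\setminus\Lambda(Q)$,
\begin{equation}\label{eq:generic}
\Big|\,|Q\cap S_{\alpha_1}\cap\ldots\cap S_{\alpha_r}|-\gamma^r|Q|\,\Big|\ls\xi M .
\end{equation}
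\end{itemize}
\end{lema}
\begin{proof}
Let $\kappa:=\xi^2/(\ell(K+1)^2)$, $h:=\lceil\xi^{-2}\rceil$ and $L:=\ell h$. Put each $m$ into each $S_\alpha$ independently with probability $\gamma$.

We have $\E|S_\alpha^*|\ls K\gamma^2M=\delta\gamma M$, and adding or removing one element of $S_\alpha$ changes $|S_\alpha^*|$ by at most $K+1$. By \eqref{eq:mcd}, property (a) fails with probability at most $\exp(\kappa M-2\xi^2M/(K+1)^2)$, which tends to $0$.

Call a set $\{\alpha_1,\ldots,\alpha_r\}\subset\ccS$ with $1\ls r<\ell$ deviant for $Q$ if \eqref{eq:generic} fails. By \eqref{eq:mcd} this has probability at most $2e^{-2\xi^2M}$, and for pairwise disjoint sets these events are independent. There are at most $|\ccS|^\ell\ls e^{\xi^2M}$ sets to consider. So the probability that some $Q$ has $h$ pairwise disjoint deviant sets is at most
\[2^M\big(2e^{-\xi^2M}\big)^h\ls2^{M+h}e^{-M},\]
which also tends to $0$. Fix an outcome for which neither failure occurs. Let $\Lambda(Q)$ be the union of a maximal family of pairwise disjoint sets deviant for $Q$. It has at most $L$ elements and it meets every deviant set. This proves (b), the case $r=0$ being trivial.
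\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:game}]
Let first $\ell=1$. Take a large prime $q\gs d$, and let $X=[d]\times\Z_q$ and $\lambda\equiv2d$. Let $\ccH$ consist of the $q^2$ lines $\{(a,u+av):a\in[d]\}$, $u,v\in\Z_q$. Two lines share at most one point and every point lies on $q$ lines. A light set has at most $q/2$ points, so it is disjoint from at least $q^2/2$ lines. Let $\ccO$ consist of those $O$ which contain, for every light $F$, a line disjoint from $F$. Let $A_1(O,F)$ consist of one such line. This strategy is winning, and for large $q$
\[\P(O_\sigma\notin\ccO)\ls2^{dq}(1-\sigma(2d))^{q^2/2}\ls e^{-Cdq}.\]
Now let $\ell\gs2$, and assume the theorem for $\ell-1$ players and all $\sigma$ and $C$.

\emph{Step 1. The board.}

Apply the induction hypothesis with the function $\sigma\circ f$ and the constant $\ln(200\ell)$. We get a board $(X',\lambda',\ccH')$ and a winning strategy $(\ccO',A_1',\ldots,A'_{\ell-1})$. With $n=|X'|$ and $\delta=2^{-n}/(100\ell)$ we have
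\begin{equation}\label{eq:first}
\P(O_{\sigma\circ f}\notin\ccO')\ls(200\ell)^{-n}\ls\delta .
\end{equation}
Put $\Delta:=\lceil(C+1)\delta^{-2}\rceil$. Take $K$ from Lemma \ref{lem:blocks}, and then $\gamma,\xi,L,M_0,\kappa$ from Lemma \ref{lem:lists}.

Next let $R$ be a multiple of $2^{t_*}$ which is sufficiently large in terms of everything chosen so far. Apply the induction hypothesis again, now with the function $t\mapsto\sigma(4Rt)$ and the constant $(2C+2)R$. We get a board $(X'',\lambda'',\ccH'')$ with a winning strategy, whose collection we denote by $\ccO''$. Put
\[N:=R|X''|,\qquad M:=\Delta N .\]
Since $N\gs R$, both lemmas apply. Take $Y$, its weights, the maps $\psi_m$ and the set $B$ from Lemma \ref{lem:blocks}.

For all different $i,j\in[\ell]$ and all $r\in[L]$, let $Z_{i,j,r}$ be a separate copy of $X''$ with weights $\lambda:=4R\lambda''$. Let $Z$ be the union of these copies and let $X$ be the disjoint union of $Y$ and $Z$. The family $\ccH$ consists of the sets $\psi_m(e)$ with $m\in B$ and $e\in\ccH'$, and of a copy of $\ccH''$ on each $Z_{i,j,r}$. By Lemma \ref{lem:blocks}(a), $(X,\lambda,\ccH)$ is a board.

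We have $|Z|\ls\ell^2LN/R\ls N$, so $|X|\ls2N$, and every light subset of $X$ has weight at most $2N$. Since $4N=4R|X''|$, it follows that
\begin{equation}\label{eq:two}
\textrm{if }F,F'\subset X\textrm{ are light, then }(F\cup F')\cap Z_{i,j,r}\textrm{ is light in }(X'',\lambda'',\ccH'').
\end{equation}

\emph{Step 2. The collection $\ccO$.}

For $O\subset\ccH$ and $m\in B$, let $O^m:=\{e\in\ccH':\psi_m(e)\in O\}$. We put $O$ in $\ccO$ if $O^m\notin\ccO'$ for at most $2\delta M$ indices $m\in B$, and the restriction of $O$ to every $Z_{i,j,r}$ belongs to $\ccO''$.

Let $O=O_\sigma$. As $f$ is increasing, the families $O^m$, $m\in B$, are independent copies of the random family in \eqref{eq:first}. The restriction of $O$ to $Z_{i,j,r}$ has the distribution for which $\ccO''$ was chosen. Hence, by \eqref{eq:mcd},
\[\P(O_\sigma\notin\ccO)\ls e^{-2\delta^2M}+\ell^2Le^{-(2C+2)N}\ls(1+\ell^2L)e^{-(2C+2)N}\ls e^{-2CN}\ls e^{-C|X|}.\]

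\emph{Step 3. The strategy.}

Define the set of \emph{seeds}
\[\ccS:=[\ell-1]\times2^Z\times\{0,1,\ldots,L\}.\]
Since $R$ is large and $N\gs R$, we have $|\ccS|\ls\ell(L+1)2^{\ell^2LN/R}\ls e^{\kappa M}$. Apply Lemma \ref{lem:lists} to $\ccS$ and to the graph on $[M]$ whose edges are the close pairs of elements of $B$. Fix the sets $S_\alpha$, the lists $\Lambda(Q)$, and an ordering of each list.

Suppose that player $i$ is given $O_i\in\ccO$ and a light set $F_i\subset X$. We first describe the play on $Y$. A player $i<\ell$ computes the set
\[D_i:=([M]\setminus B)\cup\{m\in B:\ O_i^m\notin\ccO'\ \textrm{ or }\ \lambda'(\psi_m^{-1}(F_i))>n\}.\]
By Lemma \ref{lem:blocks} and Step 2 we have $|D_i|\ls6\delta M$. The player takes the least $s\in\{0,\ldots,L\}$ for which the seed
\[\alpha_i:=(i,\,F_i\cap Z,\,s)\]
is not in $\Lambda(D_i)$. Such an $s$ exists because $|\Lambda(D_i)|\ls L$. Put
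\[Q_i:=(D_i\cap S_{\alpha_i})\cup S_{\alpha_i}^*\subset S_{\alpha_i}.\]
Lemma \ref{lem:lists}(a) and \eqref{eq:generic} with $r=1$ give
\begin{equation}\label{eq:Qi}
|Q_i|\ls7\delta\gamma M+2\xi M\qquad\textrm{for }i<\ell.
\end{equation}
For every $m\in S_{\alpha_i}\setminus Q_i$, player $i$ selects the images under $\psi_m$ of all members of $A'_i(O_i^m,\psi_m^{-1}(F_i))$. This family is defined because $m\notin D_i$.

Player $\ell$ selects nothing on $Y$ and only computes
\[Q_\ell:=\{m\in[M]:\ Y_m\cap F_\ell=\emptyset\}.\]
By Lemma \ref{lem:blocks}(c),
\begin{equation}\label{eq:Ql}
|Q_\ell|\gs(100\ell-1)\delta M .
\end{equation}

On $Z_{i,j,r}$, player $j$ selects nothing. The other $\ell-1$ players, in increasing order, take the roles of the winning strategy for $X''$, each with the restriction of his or her own family of available sets. A player $i'\notin\{i,j\}$ uses the fault set $F_{i'}\cap Z_{i,j,r}$. Player $i$ looks at the $r$-th element of $\Lambda(Q_i)$. If it exists and its middle entry $F'\subset Z$ is a light subset of $X$, then player $i$ uses the fault set $(F_i\cup F')\cap Z_{i,j,r}$. Otherwise player $i$ selects nothing there. All these fault sets are admissible by \eqref{eq:two}.

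Let $A_i(O_i,F_i)$ be the family of all sets selected by player $i$. It depends only on $(O_i,F_i)$ and it is contained in $O_i$. We check that it is separated. This is clear on $Z$, and no member of $\ccH$ meets both $Y$ and $Z$. Suppose that a set $\psi_{m''}(e)$ with $m''\in B$ meets two different selected sets, which come from indices $m,m'\in S_{\alpha_i}\setminus Q_i$. These indices lie in $B\setminus S^*_{\alpha_i}$, so they are not close, and hence $m=m'$. The two selected sets are then disjoint, so $|Y_{m''}\cap Y_m|\gs2$. By Lemma \ref{lem:blocks}(a) we get $m''=m$. This contradicts the fact that the values of $A_i'$ are separated.

\emph{Step 4. The strategy is winning.}

Suppose first that $\alpha_j\in\Lambda(Q_i)$ for some $i\in[\ell]$ and $j\in[\ell-1]$ with $i\neq j$. Let $\alpha_j$ be the $r$-th element of this list. On $Z_{i,j,r}$ player $i$ uses the fault set $(F_i\cup F_j)\cap Z_{i,j,r}$. The strategy for $X''$ is winning, so some set selected there is disjoint from $F_1\cup\ldots\cup F_\ell$.

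Suppose now that there is no such pair $i,j$. The seeds $\alpha_1,\ldots,\alpha_{\ell-1}$ are distinct, since their first entries differ. Let $S:=S_{\alpha_1}\cap\ldots\cap S_{\alpha_{\ell-1}}$ and recall that $\xi=\delta\gamma^{\ell-1}$. From \eqref{eq:generic} and \eqref{eq:Ql},
\[|Q_\ell\cap S|\gs\gamma^{\ell-1}|Q_\ell|-\xi M\gs(100\ell-2)\xi M .\]
For $i<\ell$ we have $Q_i\subset S_{\alpha_i}$. So \eqref{eq:generic}, applied to the other $\ell-2$ seeds, and \eqref{eq:Qi} give
\[|Q_i\cap S|\ls\gamma^{\ell-2}|Q_i|+\xi M\ls10\xi M .\]
As $100\ell-2>10(\ell-1)$, there is an index $m\in Q_\ell\cap S$ outside $Q_1\cup\ldots\cup Q_{\ell-1}$. All the players $1,\ldots,\ell-1$ follow the winning strategy for $X'$ on $Y_m$. Hence one of them selects a subset of $Y_m$ which is disjoint from $F_1\cup\ldots\cup F_{\ell-1}$. It is also disjoint from $F_\ell$, because $m\in Q_\ell$.
\end{proof}

\section*{Glossary}
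\begin{itemize}
\item Grid: one vertex of each type in $\Z_d^\ell$, with all edges between types that differ in one coordinate.
\item $U_i(\omega)$: a set of vertices spanning no edge of $\omega$ of direction $i$ (Theorem \ref{thm:grid}).
\item $\Phi=\prod_n\Sigma_n$: the sequences of typical outcomes. Each $\varphi\in\Phi$ gives the colouring $c_\varphi$ in \eqref{eq:colour}.
\item Pattern of level $n$: a map $\Phi_{n-1}\to\{+,-,0\}\cup[\ell]$ taking each value from $[\ell]$ at most once.
\item Safe edge: a pair whose ends get different colours under every $c_\varphi$.
\item Fragile edge: a copy of an edge of some $\Gamma^n$.
\item Light set: a set $F\subset X$ with $\lambda(F)\ls|X|$.
\item Separated family: $A\subset\ccH$ such that no member of $\ccH$ meets two members of $A$.
\item $\alpha_i$, $S_{\alpha_i}$: the seed of player $i<\ell$, and the indices of the small boards which it selects.
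\item $Q_i$, $i<\ell$: the selected indices at which player $i$ does not play.
\item $Q_\ell$: the indices $m$ with $Y_m\cap F_\ell=\emptyset$.
\item $\Lambda(Q)$: a list of at most $L$ seeds outside which \eqref{eq:generic} holds.
\end{itemize}

\end{document}
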